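# Stochastic Makespan Minimization: Beating Graham's Bound against Adaptive Policies

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of scheduling jobs with independent random sizes on $m$ identical machines so as to minimize the expected makespan. Graham's list scheduling rule is a $(2-1/m)$-approximation. To our knowledge, no ratio bounded away from $2$ was known for arbitrary distributions when $m$ is part of the input.

We show that the factor $2$ can be beaten. We give a deterministic polynomial-time algorithm that computes a single list of the jobs whose expected makespan is at most $2-\delta$ times the optimum, for a small absolute constant $\delta>0$. The guarantee holds even against adaptive policies that learn the size of each job as soon as they assign it. For the latter model, we also give a polynomial-time approximation scheme that uses $\epsilon m+\mathrm{poly}(1/\epsilon)$ additional machines. This scheme adapts the truncate-and-count approach that El Housni, Ibn Brahim and Segev developed for maximum load assortment optimization.

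## 1 Introduction

Makespan minimization on identical machines is among the oldest problems in the theory of approximation algorithms. Graham (1966) showed that placing each job on a least loaded machine, in any order, comes within a factor $2-1/m$ of the optimum. For known job sizes, this ratio was soon improved to $4/3$ (Graham, 1969), and eventually to $1+\epsilon$ (Hochbaum and Shmoys, 1987). When nothing is known about a job until it completes, the factor $2$ is asymptotically best possible (Shmoys et al., 1995).

**Informal model description.** Stochastic scheduling lies between these two extremes. We know the distribution of every job, and we learn its size only after committing it to a machine. A policy may react to the sizes that it has seen, and its performance is compared with that of an optimal policy. Graham's bound carries over to this setting, although his rule never looks at the distributions. We ask whether a polynomial-time algorithm can use them to obtain a ratio below $2$.

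**From maximizing to minimizing the maximum load.** Our approximation scheme builds on the work of El Housni et al. (2023), who steer customers toward a single product so as to *maximize* an expected maximum load. Their adaptive policy truncates the process at a load threshold, groups the relevant quantities into geometric classes, and records only how many objects have each load. A coupled simulation then carries the solution back to the original instance. We use this approach in Section 4 to compress the state space of a dynamic program.

### 1.1 Fundamental challenges

First, the standard lower bounds cannot certify any ratio below $2$. These are the expected average load and the expected largest size. Consider $n=mk$ jobs, each of size $1$ with probability $\lambda/n$ and of size $1/k$ otherwise, and let $k$, $\lambda$ and $m/\lambda$ grow. Both bounds tend to $1$. However, for any fixed $\gamma>0$, every policy starts at least $(\gamma-1/k)n$ jobs at time $1-\gamma$ or later. One of them is likely to have size $1$, so the optimum tends to $2$.

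Second, the analogue of Graham's $4/3$ rule fails. Take $mk$ deterministic jobs of size $1/k$, together with very many jobs of tiny mean, about $\lambda$ of which turn out to have size $1$ and the rest size $0$. Sorting by decreasing mean gives a makespan near $2$, whereas the reverse order gives a makespan near $1$.

Third, the objective is unstable under rounding of probabilities, unlike that of El Housni et al. With $2m$ jobs of size $0$ or $1$, the optimum jumps from about $1$ to about $2$ as the probability of size $1$ crosses $1/2$.

### 1.2 Main contributions

**Static lists.**

- *A ratio below $2$.* In Section 3, we compute in deterministic polynomial time a list whose expected makespan is within factor $2-\delta$ of the best adaptive policy, where $\delta=2^{-80}$. The constant is tiny, and we have not optimized it. The point is that it depends neither on the number of machines nor on the distributions.

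- *Starting large jobs early.* The main tool is a constant-factor guarantee for start times. If some adaptive policy is very likely to start all large jobs by time $\tau$, then our list starts them by time $O(\tau)$ with constant probability. The proof shows that one run of that policy can be summarized by one of polynomially many load profiles.

**Adaptive policies.**

- *An approximation scheme with few extra machines.* In Section 4, we compute in polynomial time an adaptive policy that uses $\epsilon m+\mathrm{poly}(1/\epsilon)$ extra machines and is within factor $1+\epsilon$ of the optimum for $m$ machines. This result assumes that sizes are revealed upon assignment. We do not obtain an approximation scheme without extra machines.

### 1.3 Related literature

**Stochastic scheduling.** The classical notion of a non-anticipatory policy was formalized by Möhring et al. (1984). For exponential jobs, sorting by decreasing mean minimizes the expected makespan (Bruno et al., 1981). Recent work on general distributions measures restricted forms of adaptivity against the adaptive optimum (Sagnol and Schmidt genannt Waldschmidt, 2021; Alemán Espinosa et al., 2026). Eberle et al. (2023) study sizes that are revealed upon assignment, on related and unrelated machines.

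For total completion time, Im et al. (2015) and Gupta et al. (2023) analyze how long jobs block machines, a phenomenon that is also central here. Hwang (2026) gives a quasi-polynomial approximation scheme for Bernoulli jobs under that objective, and Moseley et al. (2026) prove hardness results for it.

**Fixed assignments.** A separate line of work assigns all jobs in advance and compares with the best such assignment. Kleinberg et al. (2000) give a constant-factor approximation, and approximation schemes are known for exponential jobs (Goel and Indyk, 1999) and Poisson jobs (De et al., 2020). This benchmark is weaker than ours.

**Borrowed techniques.** Besides the approach of El Housni et al., we use the bucket rounding of Shmoys and Tardos (1993). Section 4 also uses the mean-preserving rounding of small sizes and the block-adaptive policies developed for stochastic knapsack and related problems (Bhalgat et al., 2011; Li and Yuan, 2013; Fu et al., 2018).

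## 2 Problem Formulation

**Jobs and machines.** There are $n$ jobs with independent sizes $X_1,\dots,X_n\ge0$. Each distribution has finite support and is given explicitly. We assume that $m<n$, since otherwise every list is optimal. Let $W=\sum_jX_j$ and $M=\max_jX_j$.

**Adaptive policies.** An adaptive policy repeatedly selects an unassigned job $j$ and a machine, based on the sizes of the jobs assigned earlier. The job *starts* at the current load $S_j$ of that machine, and $X_j$ is then revealed. The makespan is $C_{\max}=\max_j(S_j+X_j)$, and $\mathsf{OPT}$ is the minimum of $\mathbb E(C_{\max})$ over all such policies.

In the classical model, jobs are processed in real time and a size becomes known only upon completion. An adaptive policy can imitate any classical one by assigning jobs in order of their start times and omitting idle time. Hence $\mathsf{OPT}$ is also a lower bound on the classical optimum.

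**List policies.** A list policy goes through the jobs in a fixed order and assigns each to a least loaded machine. It can be run in the classical model, by starting the next job whenever a machine becomes idle. Under any list, $S_j\le(W-X_j)/m$, and therefore
$$C_{\max}\le W/m+(1-1/m)M. \tag{1}$$
Every schedule has makespan at least $\max(W/m,M)$. We scale sizes so that
$$\max\{\mathbb E(W)/m,\ \mathbb E(M)\}=1,$$
which gives $1\le\mathsf{OPT}\le2$.

**Realized and expected counts.** We will repeatedly use the following standard martingale bounds, proved in Appendix A.

**Lemma 2.1.** *Fix an adaptive policy. Suppose that, when job $j$ is assigned and before $X_j$ is revealed, we mark a set of sizes $A_j$ that may depend on the past and on $S_j$. Let $N$ be the number of jobs with $X_j\in A_j$, and let $\bar N$ be the sum of the conditional probabilities of these events. Then, for all $\alpha,\beta>0$:*

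*(a) $\mathbb E(\bar N/2-N)_+\le1$ and $\mathbb E(N-2\bar N)_+\le1$;*

*(b) $\mathbb P(N\ge\alpha,\ \bar N\le\beta)\le\beta/\alpha$;*

*(c) $\mathbb P(N=0,\ \bar N>\beta)\le\mathbb P(N\ge1)/\beta$.*

## 3 The Static Setting: A List That Beats Factor 2

Section 3.1 reduces our main result to a statement about start times. Sections 3.2–3.4 prove that statement.

### 3.1 Main results

**Theorem 3.1.** *There is a deterministic polynomial-time algorithm that computes a list whose expected makespan is at most $(2-\delta)\cdot\mathsf{OPT}$, where $\delta=2^{-80}$.*

The next theorem does not depend on our scaling of the sizes.

**Theorem 3.2.** *Given $0<\tau\le h$, we can compute in deterministic polynomial time a list with the following property. Suppose that some adaptive policy, with probability at least $1-2^{-20}$, starts every job of size greater than $h$ by time $\tau$. Then, with probability at least $1/4$, the list starts every such job by time $2^{17}\tau$.*

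**Critical instances.** Call an instance *critical* if
$$m\ge1/\delta,\qquad \min\{\mathbb E(W)/m,\ \mathbb E(M)\}\ge1-\delta,\qquad \mathsf{OPT}\le1+\delta.$$
By (1), every list is a $(2-\delta)$-approximation for an instance that is not critical. In a critical instance, all relevant quantities are nearly deterministic, as we prove in Appendix B.1.

**Lemma 3.3.** *Let $C^*$ be the makespan of an optimal policy for a critical instance. Then $\mathbb E|W/m-1|$, $\mathbb E|M-1|$ and $\mathbb E|C^*-1|$ are all at most $2^{-39}$.*

**Concluding the proof of Theorem 3.1.** We output the list of Theorem 3.2 for $\tau=2^{-18}$ and $h=1-\tau/2$. We may assume that the instance is critical.

If the optimal policy starts a job of size greater than $h$ after time $\tau$, then $C^*>1+\tau/2$. By Lemma 3.3 and Markov's inequality, this has probability at most $2^{-20}$. Hence, with probability at least $1/4$, our list starts all such jobs by time $1/2$. On this event,
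$$C_{\max}\le\max\{M+1/2,\ W/m+h\}\le2-\tau/2+|M-1|+|W/m-1|.$$
By (1), the last bound always holds once the term $-\tau/2$ is removed. Therefore,
$$\mathbb E(C_{\max})\le2-\tau/8+2^{-38}\le(2-\delta)\cdot\mathsf{OPT}.\qquad∎$$

### 3.2 The reserve of machines

**Notation.** We now fix $\tau$, $h$, and a policy $\pi$ as in the hypothesis of Theorem 3.2. A job is *long* if $X_j>\tau$, *short* otherwise, and *huge* if $X_j>h$. Let
$$p_j=\mathbb P(X_j>\tau),\qquad q_j=\mathbb P(X_j>h),\qquad Y_j=X_j\cdot\mathbf 1(X_j\le\tau).$$
For a set of jobs, $p(\cdot)$ and $q(\cdot)$ denote the corresponding sums.

A job is *early* if $\pi$ starts it by time $\tau$, and *late* otherwise. Applying Lemma 2.1(c) to the number of late huge jobs gives
$$\mathbb P\big(q(\text{late jobs})>2^{-16}\big)\le2^{-20}+2^{-4}\le1/8. \tag{2}$$

**The core.** Sort the jobs by nondecreasing $q_j/p_j$, reading $0/0$ as $0$. Let $\bar R$ be the longest prefix with $q(\bar R)\le2^{-6}$. These jobs will go at the end of our list. The remaining jobs form the *core* $R$, and we define the *reserve* as
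$$Z=m-|\{j\in R:\ j\text{ is long}\}|.$$
This is the one quantity that we never round, and its distribution does not depend on the policy. The next lemma is proved in Appendix B.2.

**Lemma 3.4.** $\mathbb P(Z\ge0)>1/2$.

Let $z$ be an integer median of $Z$, which a standard dynamic program computes. Then $0\le z\le m$, and each of the events $\{Z\le z\}$ and $\{Z\ge z\}$ has probability at least $1/2$.

To see why the reserve is useful, fix $t\le\tau$. Let $O(t)$ be the number of short core jobs with $S_j\le t<S_j+X_j$, and let $U(t)$ be the number of long core jobs with $S_j>t$. Every long job that has started by time $t$ is still running at time $t$. Hence,
$$O(t)\le Z+U(t). \tag{3}$$
In words, each long job lends a machine to the short jobs until it starts. From here on, we can afford to lose constant factors in all counts.

### 3.3 Load profiles

**Profiles.** Let $L=\lfloor\log_2(2n)\rfloor+1$. A *profile* consists of integers $0\le a\le b<L$ and times
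$$0=t_b\le t_{b-1}\le\dots\le t_a\le2\tau,$$
all multiples of $\tau/L$. Its *capacity* is the nonincreasing function $\kappa(t)=2^{\min\{i:\ t_i\le t\}}$. Intuitively, $\kappa(t)$ counts the machines that are available to short jobs at load $t$, rounded to a power of two. Since the times are monotone, there are at most $L^22^{3L}=\mathrm{poly}(n)$ profiles.

**Assignments.** Given a profile, an *assignment* sends each core job either to a level $i\in\{a,\dots,b\}$ or to a class $\bot$ of postponed jobs. Let $R_{<i}$ consist of the postponed jobs and the jobs at levels below $i$. Sending job $j$ to level $i$ costs
$$c_{ji}=\mathbb E\int_0^{Y_j}\frac{dy}{\kappa(t_i+y)},$$
and postponing it costs nothing.

**Lemma 3.5.** *Some profile admits an assignment of total cost at most $80\tau$ such that $q(\bot)\le2^{-16}$ and*
$$1+z+p(R_{<i})\ge2^i\qquad\text{for all }a\le i\le b. \tag{4}$$

*Proof.* We select one run of $\pi$ and read off a profile and an assignment from its start times.

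**Selecting a run.** For $t\le\tau$, let
$$u(t)=p(\{j\in R:S_j>t\}),\qquad v(t)=1+z+u(t),$$
and set $v(t)=v(\tau)$ for $t>\tau$. The function $v$ is nonincreasing and right-continuous, with values in $[1,2n]$. With $F_j(y)=\mathbb P(Y_j>y)$, define
$$\bar O(t)=\sum_{j\in R:\ S_j\le\min(t,\tau)}F_j(t-S_j).$$
For each fixed $t\le\tau$, both $(O(t),\bar O(t))$ and $(U(t),u(t))$ are pairs of the form $(N,\bar N)$ in Lemma 2.1. Consequently,
$$\xi_t=\big(\bar O(t)/2-O(t)\big)_++\big(U(t)-2u(t)\big)_+$$
has expectation at most $2$. By (3), we have $\bar O(t)\le2(Z+2u(t)+\xi_t)$. When $Z\le z$, it follows that $\bar O(t)/v(t)\le4+2\xi_t$.

For $t>\tau$, we have $\bar O(t)\le\bar O(\tau)$, and $\bar O(t)=0$ once $t\ge2\tau$. Thus, when $Z\le z$,
$$\int_0^\infty\frac{\bar O(t)}{v(t)}\,dt\le8\tau+2\Xi,\qquad\text{where}\quad\Xi=\int_0^\tau\xi_t\,dt+\tau\xi_\tau.$$
Since $\mathbb E(\Xi)\le4\tau$, we have $\Xi\le16\tau$ with probability at least $3/4$. Together with (2) and $\mathbb P(Z\le z)\ge1/2$, this shows that some run satisfies
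$$\int_0^\infty\frac{\bar O(t)}{v(t)}\,dt\le40\tau\qquad\text{and}\qquad q(\text{late jobs})\le2^{-16}.$$
We fix such a run.

**Reading off the profile.** Let $\ell(t)=\lfloor\log_2v(t)\rfloor$, $b=\ell(0)$ and $a=\ell(\tau)$. For $a\le i\le b$, let $\sigma_i\in[0,\tau]$ be the first time at which $\ell(t)\le i$. Set $t_b=0$, and let $t_{i-1}-t_i$ be $\sigma_{i-1}-\sigma_i$ rounded up to a multiple of $\tau/L$. Then $t_a\le2\tau$. We send each early core job $j$ to level $\ell(S_j)$ and postpone the late ones.

**Verifying (4).** For $i=a$, the left-hand side of (4) is $v(\tau)\ge2^a$. For $i>a$, we have $\sigma_{i-1}>0$, and $R_{<i}$ contains all core jobs with $S_j\ge\sigma_{i-1}$. The left-hand side is therefore at least the value of $v$ just before $\sigma_{i-1}$, which is at least $2^i$.

**Bounding the cost.** Consider a job $j$ at level $i$ and some $y\ge0$. Write $\kappa(t_i+y)=2^{i'}$, where $i'\le i$. Then
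$$\sigma_{i'}-\sigma_i\le t_{i'}-t_i\le y.$$
Since $S_j\ge\sigma_i$, we obtain $S_j+y\ge\sigma_{i'}$, and so $v(S_j+y)<2\kappa(t_i+y)$. The total cost is thus at most
$$2\sum_{j\in R\text{ early}}\int_0^\infty\frac{F_j(y)}{v(S_j+y)}\,dy=2\int_0^\infty\frac{\bar O(t)}{v(t)}\,dt\le80\tau.\qquad∎$$

### 3.4 Constructing our list

For a fixed profile, all conditions of Lemma 3.5 are linear in the assignment. We can therefore enumerate the profiles and round a linear program. The details appear in Appendix B.3.

**Lemma 3.6.** *In polynomial time, we can find a profile and an assignment of total cost at most $160\tau$ such that $q(\bot)\le2^{-15}$ and $p(R_{<i})\ge2^i-z-i-2$ for all $a\le i\le b$.*

Our list consists of the jobs at levels $b,b-1,\dots,a$, in this order, followed by the postponed jobs and then by $\bar R$. If $z<0$ or the search fails, the hypothesis of Theorem 3.2 is false, and we output an arbitrary list.

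From now on, $S_j$ denotes a start time under this list. Let $i(j)$ be the level of job $j$, and let $N_i$ be the number of long jobs in $R_{<i}$. The realized cost of the assignment is
$$\Gamma=\sum_{j\in R\setminus\bot}\int_0^{Y_j}\frac{dy}{\kappa(t_{i(j)}+y)}.$$
The next lemma is deterministic. It shows that $\Gamma$ controls how far the list falls behind the profile.

**Lemma 3.7.** *Suppose that $Z+\max(1,N_i)\ge2^i/64$ for all $a\le i\le b$. Then every long job in $R\setminus\bot$ starts by time $2\tau+64\Gamma$.*

*Proof.* Let $j^*$ be such a job. For $t<S_{j^*}$, call the first job on the list with $S_j>t$ the *head*, and let $i_t$ be its level. Note that $i_t$ is nonincreasing in $t$.

At time $t$, all $m$ machines are running predecessors of the head. The core jobs from the head onward include $j^*$ and all of $R_{<i_t}$. Hence at most $m-Z-\max(1,N_{i_t})$ predecessors are long, and at least $2^{i_t}/64$ short jobs are running.

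Introduce a clock $c(t)$, with $c(0)=0$, that advances at unit speed while $c(t)<t_{i_t}$ and is stopped otherwise. It always satisfies $c(t)\le t_{i_t}$, so it advances for a total time of at most $2\tau$. Moreover, $c(S_j)\le t_{i(j)}$ for every predecessor $j$ of $j^*$. While $j$ is running, we therefore have $c(t)\le t_{i(j)}+t-S_j$.

Suppose that the clock is stopped at time $t$. Then $c(t)=t_{i_t}$, and every running job $j$ satisfies
$$\kappa(t_{i(j)}+t-S_j)\le\kappa(c(t))\le2^{i_t}.$$
It follows that
$$\sum_{j\text{ short, running at }t}\frac1{\kappa(t_{i(j)}+t-S_j)}\ge\frac1{64}.$$
The integral of the left-hand side over $t<S_{j^*}$ is at most $\Gamma$. Thus the clock is stopped for a total time of at most $64\Gamma$. ∎

**Concluding the proof of Theorem 3.2.** Consider the following four events.

- $Z\ge z$. This fails with probability at most $1/2$.

- $z+\max(1,N_i)\ge2^i/64$ for all $a\le i\le b$. The inequality is automatic when $i\le6$ or $z\ge2^i/4$. Otherwise, Lemma 3.6 gives $\mathbb E(N_i)\ge2^{i-1}$. Since $N_i$ is a sum of independent indicators, Chebyshev's inequality gives $\mathbb P(N_i<2^{i-2})\le2^{3-i}$. The event fails with probability at most $\sum_{i\ge7}2^{3-i}=1/8$.

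- $\Gamma\le1600\tau$. Since $\mathbb E(\Gamma)\le160\tau$, this fails with probability at most $1/10$.

- No job in $\bot\cup\bar R$ is huge. This fails with probability at most $2^{-15}+2^{-6}$.

All four events occur with probability at least $1/4$. In that case, every huge job is a long job in $R\setminus\bot$. By Lemma 3.7, it starts by time $(2+64\cdot1600)\tau\le2^{17}\tau$. ∎

## 4 The Dynamic Setting: A $(1+\epsilon)$-Approximate Policy with Few Extra Machines

The instability described in Section 1.1 disappears once a small fraction of spare machines is available. In this section, we exploit that slack to compute a near-optimal adaptive policy.

### 4.1 Main result

**Theorem 4.1.** *For every fixed $\epsilon>0$, we can compute in polynomial time a randomized adaptive policy that uses at most $(1+\epsilon)m+\mathrm{poly}(1/\epsilon)$ machines and has expected makespan at most $(1+\epsilon)\cdot\mathsf{OPT}$. Here, $\mathsf{OPT}$ is the optimum for $m$ machines.*

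**Technical overview.** Following El Housni et al. (2023), we cap the loads, round the instance, describe the machines by a load histogram, and return to the original instance by simulation. Counting the remaining jobs by rounded type as well would take quasi-polynomial time. Instead, we replace the histogram by its expected evolution. The only random part of the state is then the current maximum load, which changes a bounded number of times.

**Parameters.** It suffices to obtain a ratio of $1+O(\epsilon)$ with $3\epsilon m+\mathrm{poly}(1/\epsilon)$ extra machines, where $1/\epsilon\ge4$ is an integer. We set
$$H=\epsilon^{-1},\qquad B=\epsilon^{-2},\qquad\theta=\epsilon^6,\qquad K=\epsilon^{-9},\qquad\sigma=\frac{\epsilon m}{8K}.$$
We may assume that $m\ge m_0$ for a sufficiently large $m_0=\mathrm{poly}(1/\epsilon)$. Otherwise, by (1), any list on $m_0/\epsilon$ machines has expected makespan at most $1+\epsilon$. The *capped makespan* of a schedule is $\min(C_{\max},B)$.

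### 4.2 Useful claims

**Truncating sizes and loads.** Let $X^0_j$ be distributed as $X_j$ conditioned on $X_j\le H$. Let $\mathsf{OPT}^0$ be the optimum for these sizes on $m$ machines, and put $G=\sum_j\mathbb E(X_j\mathbf 1(X_j>H))$. The next lemma is proved in Appendix C.1.

**Lemma 4.2.** *We have $\mathsf{OPT}\ge(1-\epsilon)(\mathsf{OPT}^0+G)$. Moreover, consider a policy for $X^0$ on at least $m$ machines with expected capped makespan $V$. It yields a policy for $X$ on the same machines with expected makespan at most $(1+\epsilon)V+\epsilon+G$.*

**Rounding sizes.** If $X_j^0>\theta$, let $X_j^1$ be $X^0_j$ rounded up to a multiple of $\epsilon\theta$. Otherwise, let $X^1_j=\theta$ with probability $X^0_j/\theta$, and $X^1_j=0$ with the remaining probability.

The loads below $B$ now belong to the set $\mathcal L$ of the $K$ multiples of $\epsilon\theta$ in $[0,B)$. We call $w_j=\mathbb P(X^1_j>0)$ the *mass* of job $j$. Since $w_j\le\mathbb E(X_j^0)/\theta$, the total mass is at most $m/\theta$. Appendix C.2 shows that spare machines absorb the rounding errors.

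**Lemma 4.3.** *Consider a policy for one of the instances $X^0,X^1$ with expected capped makespan $V$. It yields a policy for the other instance that uses $\lfloor\epsilon m\rfloor$ more machines and has expected capped makespan at most $(1+\epsilon)V+3\epsilon$.*

### 4.3 Constructing our policy

**Step 1: Passing to the expected histogram.** Let $k=m+\lfloor\epsilon m\rfloor$. The *histogram* counts the machines with each load in $\mathcal L$. Assigning job $j$ to a machine of load $\ell$ changes it by $\mathbf e_{\ell+X^1_j}-\mathbf e_\ell$, where $\mathbf e_{\ell'}$ is a unit vector for $\ell'\in\mathcal L$ and is zero for $\ell'\ge B$. Let $d_{j\ell}$ be the expectation of this change, noting that $\|d_{j\ell}\|_\infty\le w_j$.

The *fluid problem* has no machines. Its state consists of the set of unplayed jobs, a vector $y\in\mathbb R^{\mathcal L}$, and a *record*. Initially, $y=k\mathbf e_0$ and the record is $0$. An action $(j,\ell)$ plays job $j$ at load $\ell\in\mathcal L$. It adds $d_{j\ell}$ to $y$, and it raises the record to $\min(B,\ell+X^1_j)$ if this value is larger.

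Once all jobs are played, the cost is the record. A policy may also quit at any time, at cost $B$. A policy has *slack* $s$ if it keeps every coordinate of $y$ at least $-s$. The next lemma is proved in Appendix C.3.

**Lemma 4.4.** *(a) A policy for $X^1$ on $k$ machines with expected capped makespan $V$ yields a fluid policy with slack $\sigma$ and expected cost at most $V+\epsilon$.*

*(b) A fluid policy with slack $5\sigma$ and expected cost $V$ yields a policy for $X^1$ on at most $k+\epsilon m$ machines with expected capped makespan at most $V+\epsilon$.*

**Step 2: Bounding the number of rounds.** A *block policy* plays a whole set of actions, called a block, in each round. It chooses that block based only on the records observed at the ends of earlier rounds. Let $V^*$ be the optimal expected cost of a fluid policy with slack $\sigma$. Appendix C.4 proves the following.

**Lemma 4.5.** *There is a block policy with at most $D=\mathrm{poly}(1/\epsilon)$ rounds and expected cost at most $V^*+2\epsilon$. Each of its blocks has mass at most $\sigma/K$, and $y\ge-3\sigma$ holds at the end of every round.*

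**Step 3: Solving a reduced dynamic program.** A block policy is a tree of constant size, so a dynamic program over the jobs can find a near-optimal one. The details are in Appendix C.5.

**Lemma 4.6.** *In polynomial time, we can compute a fluid policy with slack $5\sigma$ and expected cost at most $V^*+3\epsilon$.*

**Step 4: Recovering the policy.** Lemmas 4.3 and 4.4(a) give $V^*\le(1+\epsilon)\mathsf{OPT}^0+4\epsilon$. We take the policy of Lemma 4.6 and apply Lemmas 4.4(b), 4.3 and 4.2, in this order. Each of these transformations takes polynomial time per assignment. The resulting policy uses at most $(1+3\epsilon)m$ machines, and its expected makespan is at most
$$(1+\epsilon)^3\mathsf{OPT}^0+G+O(\epsilon)\le(1+O(\epsilon))\cdot\mathsf{OPT}.$$
This proves Theorem 4.1. ∎

## 5 Concluding Remarks

We have shown that knowing the job size distributions suffices to beat Graham's factor $2$ on any number of machines, even with a fixed list. Several questions remain.

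**An approximation scheme without extra machines?** Our constant $\delta$ is very far from any known obstacle. A scheme would have to control the number of available machines much more accurately than Theorem 4.1 does. The reserve of Section 3.2 achieves this for a single size threshold only.

**The adaptivity gap of lists?** Theorem 3.1 shows that the best list is always within factor $2-\delta$ of the best adaptive policy. We do not know the worst-case value of this ratio.

**Sizes revealed upon completion.** Theorem 3.1 holds in both information models, whereas Theorem 4.1 does not cover the classical one. In that model, the jobs that are still running carry partial information about the record.

## A Proof of Lemma 2.1

An indicator $I$ with mean $x$ satisfies $\mathbb E(e^{-I})\le e^{-x/2}$ and $\mathbb E(e^I)\le e^{2x}$. Conditioning job by job, in order of assignment, shows that $e^{\bar N/2-N}$ and $e^{N-2\bar N}$ have expectation at most $1$. Part (a) follows, since $x_+\le e^x$.

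For (b), count a job only if the running sum of conditional probabilities, including its own, is at most $\beta$. This count has expectation at most $\beta$, and it equals $N$ when $\bar N\le\beta$. Now apply Markov's inequality.

For (c), sum the conditional probabilities up to and including the first job with $X_j\in A_j$, or over all jobs if there is none. This sum has expectation $\mathbb P(N\ge1)$, and it equals $\bar N$ when $N=0$. Markov's inequality applies again. ∎

## B Proofs from Section 3

### B.1 Proof of Lemma 3.3

Since $\mathbb P(M>2)\le1/2$, independence gives
$$\tfrac12\sum_j\mathbb E(X_j-2)_+\le\sum_j\mathbb E(X_j-2)_+\cdot\mathbb P\Big(\max_{i\ne j}X_i\le2\Big)\le\mathbb E(M)\le1.$$
The sum $\sum_j\min(X_j,2)$ has variance at most $2\mathbb E(W)\le2m$. Hence $\mathbb E|W-\mathbb E(W)|\le\sqrt{2m}+4$, and so $\mathbb E|W/m-1|\le\sqrt{2\delta}+5\delta$.

The variables $C^*-W/m$ and $C^*-M$ are nonnegative, and each has expectation at most $2\delta$. All three quantities in the lemma are therefore at most $\sqrt{2\delta}+9\delta\le2^{-39}$. ∎

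### B.2 Proof of Lemma 3.4

We may assume that $R\ne\emptyset$. Let $j_0$ be the first core job in the sorted order, and let $\lambda=q_{j_0}/p_{j_0}>0$. Then $q_j\ge\lambda p_j$ on $R$, and $q_j\le\lambda p_j$ on $\bar R$.

Let $N'$ count the late long jobs in $R$, and let $N''$ count the early long jobs in $\bar R$. No machine receives two early long jobs, so $Z\ge N''-N'$.

Let $\mathcal E$ be the event that $q(\text{late jobs})\le2^{-16}$, which has probability at least $7/8$ by (2). On $\mathcal E$, we have $\bar N'\le2^{-16}/\lambda$, in the notation of Lemma 2.1.

**Case 1: $\lambda\ge2^{-13}$.** Lemma 2.1(b) gives $\mathbb P(N'\ge1,\ \mathcal E)\le1/8$. Thus $\mathbb P(Z<0)\le1/4$.

**Case 2: $\lambda<2^{-13}$.** Here $q_{j_0}<2^{-13}$, so the maximality of $\bar R$ gives $q(\bar R)>2^{-6}-2^{-13}$. On $\mathcal E$, the early jobs of $\bar R$ have total $q$-value at least $2^{-7}$, and hence $\bar N''\ge2^{-7}/\lambda$.

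Put $\alpha=2^{-9}/\lambda>16$. If $\mathcal E$ occurs and $N''<\alpha$, then $\bar N''/2-N''>\alpha$. By Lemma 2.1(a), this has probability at most $1/16$. By Lemma 2.1(b), $\mathbb P(N'\ge\alpha,\ \mathcal E)\le2^{-7}$. Altogether,
$$\mathbb P(Z<0)\le1/8+1/16+2^{-7}<1/2.\qquad∎$$

### B.3 Proof of Lemma 3.6

For each profile, we solve a linear program over fractional assignments $x$. It minimizes
$$\frac1{80\tau}\sum_{j,i}c_{ji}x_{ji}+2^{16}\sum_jq_jx_{j\bot}$$
subject to the fractional form of (4). By Lemma 3.5, some profile has value at most $2$. We fix such a profile and its solution.

For each class, meaning a level or $\bot$, sort its fractional jobs by nonincreasing $p_j$. Cut them in this order into buckets holding one unit of $x$-value each, where the last bucket may hold less. This defines a fractional matching between jobs and buckets that covers every job and every full bucket. By the integrality of the bipartite matching polytope, we can find an integral matching on the same support that covers them as well and has no larger objective value. Its cost is at most $160\tau$, and $q(\bot)\le2^{-15}$.

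The job matched to a full bucket has $p$-value at least the fractional $p$-value of the next bucket. Each class therefore loses at most the $p$-value of its first bucket, which is at most $1$. Since $R_{<i}$ consists of at most $i+1$ classes, (4) gives $p(R_{<i})\ge2^i-z-i-2$. ∎

## C Proofs from Section 4

### C.1 Proof of Lemma 4.2

By Markov's inequality, $\mathbb P(M\le H)\ge1-\epsilon$. Conditioned on this event, the sizes are distributed as $X^0$, so the event contributes at least $(1-\epsilon)\mathsf{OPT}^0$ to $\mathsf{OPT}$. The event that only job $j$ exceeds $H$ contributes at least $(1-\epsilon)\mathbb E(X_j\mathbf 1(X_j>H))$. These events are disjoint, which proves the first claim.

For the second claim, let $W^0=\sum_jX^0_j$. Follow the given policy until some load reaches $B$, which happens with probability at most $V/B$. From then on, always use a least loaded machine. If we do switch, the makespan is at most $B+H+(W^0/m-B)_+$.

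Since $\mathbb E((W^0/m)^2)\le1+H$, we have $\mathbb E(W^0/m-B)_+\le(1+H)/(4B)\le\epsilon$. The expected makespan for $X^0$ is thus at most $V+HV/B+\epsilon=(1+\epsilon)V+\epsilon$.

To run this policy on $X$, report a fresh sample of $X_j^0$ whenever $X_j>H$. This adds at most $G$ to the expected makespan. ∎

### C.2 Proof of Lemma 4.3

On observing one of $X_j^0,X_j^1$, we sample the other from its conditional distribution. We may therefore assume that both are revealed together. Define the error
$$e_j=(X_j^1-X_j^0)\cdot\mathbf 1(X_j^0\le\theta).$$
It satisfies $\mathbb E(e_j)=0$, $|e_j|\le\theta$ and $\mathbb E(e_j^2)\le\theta\,\mathbb E(X_j^0)$. Moreover,
$$X_j^0+e_j\le X_j^1\le(1+\epsilon)X_j^0+e_j. \tag{5}$$

We simulate the given policy, letting a physical machine host each of its machines. As soon as the total error on a host exceeds $\epsilon$ in absolute value, we retire that host and replace it by an empty spare.

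Suppose first that spares are unlimited. The total error on every host is at most $2\epsilon$ in absolute value. By (5), its load is at most $1+\epsilon$ times the simulated makespan, plus $2\epsilon$.

The host of a job is chosen before its error is drawn. Hence the squared total errors of all hosts sum in expectation to $\sum_j\mathbb E(e_j^2)\le\theta m$. The expected number of retirements is therefore at most $\theta m/\epsilon^2=\epsilon^4m$. More than $\lfloor\epsilon m\rfloor$ spares are needed with probability at most $\epsilon^3$. In that case we finish arbitrarily, which adds at most $B\epsilon^3=\epsilon$ to the expected capped makespan. ∎

### C.3 Proof of Lemma 4.4

When actions are carried out on machines, each coordinate of the histogram minus the same coordinate of $y$ is a martingale, up to a constant initial offset. Job $j$ contributes conditional variance at most $w_j$. By Kolmogorov's maximal inequality, the probability that some coordinate ever deviates by more than $\sigma$ is at most
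$$\frac{Km}{\theta\sigma^2}\le\epsilon^3,$$
where we use $m\ge m_0$. This event contributes at most $B\epsilon^3=\epsilon$ to any capped cost.

For (a), copy the actions of the given policy. Quit if a load reaches $B$, or if the next action would push a coordinate of $y$ below $-\sigma$. Histograms are nonnegative, so in the second case the given policy is about to incur a deviation greater than $\sigma$.

For (b), add $\lceil6\sigma\rceil+1\le8\sigma$ empty machines for each $\ell\in\mathcal L$, and give them the nominal load $\ell$. This takes at most $8K\sigma=\epsilon m$ machines. Carry out each action $(j,\ell)$ on a machine of nominal load $\ell$, and increase that nominal load by $X^1_j$. Such a machine exists unless a deviation greater than $\sigma$ has occurred. In that case, or if the fluid policy quits, finish arbitrarily.

True loads never exceed nominal loads. Hence, without a large deviation, the capped makespan is at most the fluid cost. ∎

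### C.4 Proof of Lemma 4.5

Fix an optimal fluid policy with slack $\sigma$ whose action is a deterministic function of the state. As long as the record does not change, this policy follows a predetermined sequence of actions. The *hazard* of an action is the probability that it raises the current record. Put $\mu=\sigma/K\ge2$ and $\zeta=\epsilon/(BK)$.

**Simulating the policy in blocks.** In each round, take the longest prefix of the predetermined sequence with total hazard at most $\zeta$ and mass at most $\mu$. If this prefix is empty, take the first action alone. Play these actions as one block, and report their outcomes to the simulated policy in order, stopping at the first outcome that raises its record.

The actions that were played but not reported are *surplus*. If a surplus job appears in a later block, we do not play it again, and we report a fresh sample instead. The simulated run then has exactly the law of the optimal policy. We quit if it quits.

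**Slack and cost.** The simulated record rises at most $K$ times, so the surplus jobs have total mass at most $K\mu=\sigma$. Each of them causes at most one extra action and one omitted action. At the end of a round, our vector $y$ thus differs from the simulated one by at most $2\sigma$ in every coordinate.

Each time surplus actions arise, they exceed the previous simulated record with conditional probability at most $\zeta$. Our record therefore exceeds the simulated one with probability at most $K\zeta$, which costs at most $\epsilon$.

**The number of rounds.** At most $K+1$ blocks either raise the simulated record or end the run. Every other block, together with the next simulated action, has hazard greater than $\zeta$ or mass greater than $\mu$. Each simulated action is counted at most twice in this way.

The simulated actions have total mass at most $m/\theta$. Their expected total hazard is the expected number of rises, which is at most $K$. The expected number of rounds is therefore at most
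$$D_0=K+1+\frac{2m}{\theta\mu}+\frac{2K}{\zeta}=\mathrm{poly}(1/\epsilon).$$
By Markov's inequality, quitting after $D=\lceil D_0B/\epsilon\rceil$ rounds costs at most another $\epsilon$.

**Removing the additional information.** Consider the finite Markov decision process in which we play at most $D$ blocks, subject to the mass and slack conditions of the lemma. We have described a randomized, history-dependent policy for it with expected cost at most $V^*+2\epsilon$.

This process has an optimal deterministic policy that depends only on the round, the unplayed jobs, $y$ and the record. The unplayed jobs and $y$ are determined by the earlier blocks. By induction, each block is a function of the earlier records. ∎

### C.5 Proof of Lemma 4.6

A block policy is a tree of depth at most $D$ whose branches are labeled by records. Each inner node holds a block, and each leaf is labeled *finish* or *quit*. We enumerate the constantly many labeled shapes.

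Given a shape, a *plan* for a job is a set of inner nodes, each with a load in $\mathcal L$. It must meet every root-to-leaf path at most once, and exactly once if the leaf is labeled *finish*. Choosing one of the constantly many plans for every job specifies a block policy.

**Signatures.** Let $\xi=\epsilon/(2BDK)$. The *signature* of a choice of plans records the following data for the block at each node:

- its mass and the vector $\sum d_{j\ell}$, where every summand is rounded down to a multiple of $1/n$;
- for each $t\in\mathcal L$, the product $\prod\mathbb P(\ell+X^1_j\le t)$, where every factor is rounded down to a power of $1-\xi/n$, and a product that falls below $\xi$ is recorded as $0$.

There are $n^{O_\epsilon(1)}$ signatures. The signature after adding a job depends only on the previous signature and on the plan of that job. A dynamic program over the jobs can therefore compute one representative of every attainable signature.

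**Comparing with the best block policy.** Consider the representative that has the same shape and signature as the policy of Lemma 4.5. At each node, the masses of the two policies differ by at most $1$, and so do the coordinates of their vectors. For $m\ge m_0$, the representative thus has blocks of mass at most $\sigma$, and it satisfies $y\ge-3\sigma-D\ge-4\sigma$ at the end of every round. Its slack is at most $5\sigma$ for any order of play within blocks.

Every true product exceeds its recorded value by an amount in $[0,2\xi]$. At each node, the two distributions of the next record are therefore within total variation distance $2K\xi$. It follows that the expected costs differ by at most $2BDK\xi=\epsilon$.

Finally, we evaluate every representative exactly. We return the cheapest one whose blocks have mass at most $\sigma$ and that satisfies $y\ge-4\sigma$ at the end of every round. ∎
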